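\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\di}{\partial}
\newcommand{\no}[1]{\|#1\|}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\begin{document}
\title[The exact loss of derivatives]{The exact loss of derivatives for nondegenerate systems of complex vector fields and their sums of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a system of complex vector fields in $\R^n$ and a covector we attach a number $\nu$, read from the derived flag and its Levi forms. Every system loses at most $\frac\nu2-1$ derivatives. If the Levi forms are nondegenerate, this is the exact loss, and the sum of squares is microhypoelliptic if and only if $\nu<\infty$, with a loss of exactly $\nu-2$ derivatives. We deduce the loss of a generic system; it tends to infinity with the dimension.
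\vskip0.2cm
\noindent
MSC: 35H10, 35H20, 35N10, 32W10
\end{abstract}
\maketitle

\section{Estimates for vector fields and sums of squares in $\R^n$}
\label{s1}
A system $X=(X_1,\dots,X_r)$ of smooth vector fields in $\R^n$ satisfies the bracket condition of step $h$ when
\begin{equation}
\label{bracket}
\text{the commutators of length $\le h$ of the $X_\mu$'s span $\C\otimes T\R^n$.}
\end{equation}
For real fields, H\"ormander's theorem \cite{H67} then says that the sum of squares
$$
P=X^*X=\sum_{\mu=1}^rX_\mu^*X_\mu
$$
is subelliptic and hypoelliptic. Siu asked what remains of this for complex fields. Kohn \cite{K05} proved that subellipticity holds for $h=2$ and can fail from $h=3$ on. In $\C\times\R$, with $L=\di_z+i\bar z\di_t$, the pair $\{\bar L,\bar z^kL\}$ has step $k+2$, and its sum of squares is hypoelliptic but loses $k-1$ derivatives. Bove, Derridj, Kohn and Tartakoff \cite{BDKT06}, and then Khanh, Pinton and Zampieri \cite{KPZ12}, carried this example to classes of rigid hypersurfaces of finite type in $\C^2$.

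In the introduction of \cite{K05}, Kohn expected that general complex systems could also be treated. Some hypothesis besides \eqref{bracket} is needed, because Christ \cite{Ch05} and Bove, Mughetti and Tartakoff \cite{BMT13} found systems which satisfy \eqref{bracket} and whose sum of squares is not hypoelliptic. We solve the problem here under a condition of Levi nondegeneracy. The dimension, the number of fields and the step are arbitrary, and no symmetry is assumed.

The loss is governed by the derived flag of the system rather than by its step. Put
$$
\cB_0=\{X_1,\dots,X_r\},\qquad \cB_{j+1}=\cB_j\cup\{[Y,Z]:\ Y,Z\in\cB_j\},
$$
let $\cD_j$ be the module generated by $\cB_j$ over the smooth complex functions, and set $\cD_j=0$ for $j<0$. Thus $[\cD_j,\cD_j]\subset\cD_{j+1}$. No conjugate field enters this construction. At a point $\rho=(x,\xi)$ of $T^*\R^n\setminus0$ we have the Levi form
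$$
\cL_\rho(Y,Z)=\tfrac1i\langle\xi,[Y,\bar Z](x)\rangle .
$$
It is Hermitian, and $\cL_\rho(fY,Z)=f(x)\cL_\rho(Y,Z)$ when $\xi$ annihilates $Y(x)$.

\begin{Def}
\label{d1}
The \emph{depth} $\nu(\rho)\in\{0,1,\dots,\infty\}$ is the supremum of the integers $k\ge0$ such that
\begin{equation}
\label{depth}
\xi\text{ annihilates }\cD_{k-1}(x)\qquad\text{and}\qquad \cL_\rho\ge0\text{ on }\cD_{k-2}.
\end{equation}
The point $\rho$ is \emph{nondegenerate} if, for every integer $0\le j\le\nu(\rho)-2$, the module $\cD_j$ is generated near $x$ by fields $Z_1,\dots,Z_q$ whose Levi matrix $(\cL_\rho(Z_a,Z_b))$ is invertible. We put $\nu(x)=\sup_{\xi\ne0}\nu(x,\xi)$.
\end{Def}

These Levi matrices are semidefinite by \eqref{depth}, and $\cL_\rho(Z,Z)=0$ if $Z(x)=0$. So nondegeneracy means that each $\cD_j$, $j\le\nu(\rho)-2$, has constant rank near $x$ and that $\cL_\rho$ is positive definite on its fiber. The condition is empty for $\nu(\rho)\le1$. The depth is upper semicontinuous, and the nondegenerate points of finite depth form an open set. Under \eqref{bracket} we have $\nu\le h-1$.

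We write $H^s_\rho$ for the distributions which are microlocally in $H^s$ at $\rho$. An operator $E$, which will be $X$ or $P$, \emph{loses at most $l$ derivatives} at $\rho$ if
$$
Eu\in H^{s+l}_\rho\ \Longrightarrow\ u\in H^s_\rho\qquad\text{for all $s\in\R$ and all distributions $u$.}
$$
It loses \emph{exactly} $l$ derivatives if no smaller number has this property. A negative loss is a gain. The loss at $x$ is defined in the same way with local Sobolev spaces. We call $E$ \emph{microhypoelliptic} at $\rho$ if $\rho\notin WF(Eu)$ implies $\rho\notin WF(u)$.

Our first result holds for every system.

\begin{Thm}
\label{t1}
If $u$ is a distribution and $Xu\in H^s_\rho$, then
\begin{equation}
\label{half}
Zu\in H_\rho^{s-\frac j2}\qquad\text{for all $Z\in\cD_j$ and all $j\ge0$.}
\end{equation}
If $\nu(\rho)<\infty$, the system $X$ loses at most $\frac{\nu(\rho)}2-1$ derivatives at $\rho$. In particular, a system of step $h$ loses at most $\frac{h-3}2$ derivatives.
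\end{Thm}

For $h=2$ this is Kohn's gain of $\frac12$, and for $h\ge3$ the bound $\frac{h-3}2$ is attained by Kohn's pair (Remark~\ref{rK}). His examples are therefore the worst possible systems of their step. Nothing is assumed in \eqref{half} about the regularity of $u$ itself. This is essential when derivatives are lost.

The main result concerns the sum of squares.

\begin{Thm}
\label{t2}
Let $\rho$ be a nondegenerate point of depth $\nu$.
\begin{enumerate}
\item[(i)] If $\nu<\infty$, then $X$ and $P$ are microhypoelliptic at $\rho$. At this point $X$ loses exactly $\frac\nu2-1$ derivatives and $P$ loses exactly $\nu-2$ derivatives.
\item[(ii)] If $\nu=\infty$, there is a distribution $u$ with $Xu$ smooth and $\rho\in WF(u)$. Hence neither $X$ nor $P$ is microhypoelliptic at $\rho$.
\end{enumerate}
\end{Thm}

The distributions which prove optimality in (i) have $Xu$, respectively $Pu$, in the required Sobolev space on a full neighborhood of the base point. We thus get a version of H\"ormander's theorem for complex fields.

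\begin{Cor}
\label{c1}
Assume that all points over $x$ are nondegenerate. Then $P$ is hypoelliptic in a neighborhood of $x$ if and only if $\nu(x)<\infty$, and in this case it loses exactly $\nu(x)-2$ derivatives at $x$. In particular, \eqref{bracket} implies hypoellipticity.
\end{Cor}

Once $\nu\ge2$, there is no gain with which to absorb the commutator of $X$ with a cut-off. We correct an arbitrary self-adjoint microlocalizer $A$, descending the derived flag one level at a time. The outcome is a self-adjoint $\tilde A$ such that $[X,\tilde A]u$ is half a derivative better than $AXu$, however large the loss of the system may be.

For the two examples below we use, in $\C^m_z\times\R_t$, the fields
$$
\bar L_a=\di_{\bar z_a}-iz_a\di_t,\qquad M_a=\di_{z_a}-i\bar z_a\di_t,\qquad a=1,\dots,m.
$$
These $2m$ fields commute, and their Levi matrix at $(0,dt)$ is twice the identity.

\begin{Exa}
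Let $m\ge2$ and deform the CR structure of the Heisenberg group to the non-integrable structure
$$
X_a=\bar L_a\ \ (a\ne2),\qquad X_2=\bar L_2+\sum_{a=1}^m\bar z_1^{\,a}M_a+\bar z_1^{\,m+1}\di_t .
$$
Put $Y_j=(\operatorname{ad}X_1)^jX_2$. Then $\cD_j$ is generated by the $X_a$'s and $Y_1,\dots,Y_j$. The covector $dt$ annihilates $\cD_m(0)$, while $Y_{m+1}=(m+1)!\,\di_t$. In the Levi matrix of $\cD_{m-1}$ at $(0,dt)$ we may replace $X_a$ by $\bar L_a$ and $Y_j$ by $j!M_j$. Hence $(0,dt)$ is nondegenerate of depth $m+1$. All other directions over $0$ have depth $\le1$. So $P$ is hypoelliptic near $0$ and loses exactly $m-1$ derivatives.
\end{Exa}

\begin{Exa}
Hypoellipticity with loss can be stable under all small perturbations of the fields. In $\C^3\times\R$ take
$$
X_1=\bar L_1,\qquad X_2=\bar L_2+\bar z_1\bar L_3+(\bar z_1^3+\bar z_1\bar z_2^2)\di_t .
$$
With $Y=[X_1,X_2]=\bar L_3+(3\bar z_1^2+\bar z_2^2)\di_t$ we have
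$$
[X_1,Y]=6\bar z_1\di_t,\qquad [X_2,Y]=2\bar z_2\di_t,\qquad [X_1,[X_1,Y]]=6\di_t .
$$
Fix a small ball about $0$ and consider any pair which is $C^\infty$-close to this one. The points of depth $\ge2$ over the ball form a ray bundle close to $\R_+dt$. They are nondegenerate and have depth $\le3$. The depth is $3$ on the common zero set of two functions close to $6\bar z_1$ and $2\bar z_2$, and this set is not empty by the implicit function theorem. Thus the sum of squares of every such pair is hypoelliptic in the ball and loses exactly one derivative there.
\end{Exa}

We turn to the relation with earlier work. The case $\nu=1$ is H\"ormander's classical estimate with gain $\frac12$ \cite{H66}. Kohn's theorem for step $2$ has been revisited and extended by Parmeggiani \cite{P22}, and other sufficient conditions for subellipticity of complex systems are due to Altomani, Hill, Nacinovich and Porten \cite{AHNP10}. Loss for systems was studied in $\R^3$ in \cite{KPZ12} and by Baracco and Zampieri \cite{BZ12}. For sums of squares, the closest general theory is that of Parenti and Parmeggiani \cite{PP05}. They reduce the hypoellipticity with large loss of certain operators with symplectic characteristics to that of an operator in fewer variables, and in \cite{PP07} they apply this to the examples of Kohn and Christ. Chinni \cite{C11} gave another proof of Kohn's theorem.

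As for the methods, our proof of \eqref{half} starts from the integration by parts in \cite[Theorem A]{K05}. The formula which corrects the microlocalizers is modeled on Tartakoff's balanced cut-offs \cite{T80}, used for Kohn's operator in \cite{BDKT06}. The energy identity is that of Kohn and Nirenberg \cite{KN65}, and optimality is tested on Gaussian wave packets in the manner of H\"ormander.

Theorem~\ref{t2} makes no claim at degenerate points, where several things can happen. A system can lose less than $\frac\nu2-1$ derivatives, as real systems of high step and the weakly pseudoconvex systems of \cite{KPZ12} do. The sum of squares can fail to be hypoelliptic although $\nu<\infty$, as in \cite{Ch05} and \cite{BMT13}. Kohn's pair is degenerate too, since its rank jumps, but our proof adapts to it (Remark~\ref{rK}).

\section{Generic systems in $\R^n$}
\label{s2}
For a generic system the largest depth over a point is attained at a nondegenerate covector. So the results of Section~\ref{s1} determine its loss.

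\begin{Thm}
\label{t3}
Let $r\ge2$ and let $J$ be the space of $(n+1)$-jets at $0$ of systems of $r$ complex vector fields in $\R^n$. There is an open dense set $\mathcal O\subset J$ such that every system with jet in $\mathcal O$ has the following properties.
\begin{enumerate}
\item[(i)] It satisfies the bracket condition near $0$ and loses exactly $\frac{\nu(0)}2-1$ derivatives at $0$.
\item[(ii)] There is a nondegenerate point over $0$ of depth $\nu(0)$. At this point $P$ is microhypoelliptic and loses exactly $\nu(0)-2$ derivatives.
\item[(iii)] If $k\ge2$ and $n\ge(2r)^{2^k}$, then $\nu(0)\ge k$.
\end{enumerate}
\end{Thm}

Thus the failure of subellipticity is not confined to special examples. For $n\ge(2r)^4$ a generic system of $r$ complex fields gains nothing, and in general it loses at least $\frac12\log_2\log n-C_r$ derivatives. A generic system may also have degenerate points. We do not know whether $P$ is microhypoelliptic at all of them.

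\section{Preliminaries}
\label{s3}
All statements are local, so we assume that the vector fields and the distributions have compact support in $\R^n$. We write $\no{\cdot}_t$ and $(\cdot,\cdot)_t$ for the norm and the scalar product of $H^t$, omit $t$ when it is $0$, and put $\Lambda=(1-\Delta)^{\frac12}$. We use the standard pseudodifferential calculus \cite[Section 18.1]{H85}.

Regularization forces us to work uniformly in parameters. A \emph{family} $v$ is a collection of distributions, indexed by an arbitrary set, which are supported in a fixed compact set and bounded in some $H^{-N}$. Likewise $\Psi^m$ denotes the families of pseudodifferential operators whose symbols are bounded in $S^m_{1,0}$ and which are uniformly properly supported. A single distribution or operator is a constant family. Families with different index sets are combined by taking the product of these sets. Constants in $\lesssim$ never depend on the indices.

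Fix an open cone $\Gamma\subset T^*\R^n\setminus0$. An element of $\Psi^m$ is \emph{supported in $\Gamma$} if its symbols are uniformly of order $-\infty$ outside a fixed closed subcone of $\Gamma$ with compact base. We write $v\in\cH^t$ if $Av$ is bounded in $H^t$ for every $A\in\Psi^0$ supported in $\Gamma$. The calculus gives the following facts.
\begin{itemize}
\item $\Psi^m$ maps $\cH^t$ into $\cH^{t-m}$.
\item If $A$ is supported in $\Gamma$ and $Av\in\cH^t$, then $Av$ is bounded in $H^t$, and $(g,Av)$ is bounded for every $g\in\cH^{-t}$.
\end{itemize}
We denote by $J_\epsilon$, $0<\epsilon\le1$, the convolution with a real even Friedrichs mollifier. This is a self-adjoint element of $\Psi^0$.

\begin{Lem}
\label{l1}
Let $Z$ be a complex vector field and $t\in\R$. Then
\begin{equation}
\label{conj}
\no{\bar Zw}_t\lesssim\no{Zw}_t+\no{w}_{t+\frac12},\qquad w\in C^\infty_c .
\end{equation}
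Moreover, let $v$ be a family with $Zv\in\cH^t$.
\begin{enumerate}
\item[(a)] If $v\in\cH^{t+\frac12}$, then $\bar Zv\in\cH^t$.
\item[(b)] If $\cL_\rho(Z,Z)<0$ for all $\rho\in\Gamma$, then $v\in\cH^{t+\frac12}$.
\end{enumerate}
\end{Lem}

\begin{proof}
The operator $Z^*+\bar Z$ is a multiplication, and
\begin{equation}
\label{ibp}
\no{Z^*w}^2=\no{Zw}^2+([Z,Z^*]w,w).
\end{equation}
Applying this to $\Lambda^tw$ gives \eqref{conj}. For (a), apply \eqref{conj} to $w=J_\epsilon Av$, with $A\in\Psi^0$ supported in $\Gamma$, and let $\epsilon\to0$.

For (b) we may assume $v\in\cH^t$, by induction in steps of $\frac12$. Let $w=J_\epsilon Av$ with $A\in\Psi^t$ supported in $\Gamma$. The principal symbol of $[Z,Z^*]$ at $\rho$ is $\cL_\rho(Z,Z)$. So \eqref{ibp} and G\aa rding's inequality give $\no w^2_{\frac12}\lesssim\no{Zw}^2+\no w^2+1\lesssim1$.
\end{proof}

The lower bounds for the loss come from approximate first integrals. Let $\rho=(0,\xi)$. A \emph{phase} is a smooth function near $0$ with $\varphi(0)=0$, $d\varphi(0)=\xi$ and $\operatorname{Im}\varphi''(0)>0$.

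\begin{Lem}
\label{l2}
If $\rho$ is nondegenerate of depth $\nu\le\infty$, there is a phase $\varphi$ such that $X\varphi=O(|x|^\nu)$. For $\nu=\infty$ this means that $X\varphi$ is flat at $0$.
\end{Lem}

\begin{proof}
For $\nu\le1$ take $\varphi=\xi\cdot x+i|x|^2$. Let $\nu\ge2$. We prove two statements for each integer $0\le j\le\nu-2$. In both, $Z_1,\dots,Z_q$ are the generators of $\cD_j$ given by Definition~\ref{d1}.

\smallskip
(A) \emph{There is a phase with $\cD_j\varphi=O(|x|^2)$.}

Give $\C^{2n}$ the symplectic form $\omega((e,b),(e',b'))=e\cdot b'-e'\cdot b$. To a field $Z=z(x)\cdot\di_x$ attach the vector $\theta(Z)=(z(0),\nabla(\xi\cdot z)(0))$. Then
\begin{equation}
\label{theta}
\langle\xi,[Y,Z](0)\rangle=\omega(\theta(Y),\theta(Z)).
\end{equation}
Since $\xi$ annihilates $\cD_{j+1}(0)$, the span $V$ of the $\theta(Z_a)$ is isotropic. The Hermitian form $\frac1i\omega(v,\bar v)$ is positive definite on $V$. Hence $\omega$ is nondegenerate on $V\oplus\bar V$, and the $\omega$-orthogonal of this space has a real symplectic basis $\{f_c,g_c\}$ with $\omega(f_c,g_c)=1$.

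Adjoining the vectors $f_c-ig_c$ to $V$, we get a Lagrangian subspace on which $\frac1i\omega(v,\bar v)$ is positive definite. It contains no vector $(0,b)\ne0$, so it equals $\{(e,-Se):e\in\C^n\}$ for a symmetric matrix $S$. On it $\frac1i\omega(v,\bar v)=2(\operatorname{Im}S)e\cdot\bar e$, so $\operatorname{Im}S>0$. Put $\varphi=\xi\cdot x+\frac12Sx\cdot x$. If $\theta(Z_a)=(e_a,b_a)$, then $Z_a\varphi=(b_a+Se_a)\cdot x+O(|x|^2)=O(|x|^2)$.

\smallskip
(B) \emph{If $p\ge2$ and $\cD_{j+1}\varphi=O(|x|^p)$, there is a homogeneous polynomial $g$ of degree $p+1$ with $\cD_j(\varphi-g)=O(|x|^{p+1})$.}

Let $g_a$ be the Taylor term of degree $p$ of $Z_a\varphi$, and put $D_a=e_a\cdot\di_x$. The term of degree $p-1$ of $[Z_a,Z_b]\varphi$ is $D_ag_b-D_bg_a$, and it vanishes by hypothesis. The vectors $e_a$ are linearly independent, so the $D_a$ are partial derivatives in suitable complex linear coordinates. Poincar\'e's lemma for polynomials gives $g$ with $D_ag=g_a$ for all $a$. This proves (B).

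\smallskip
If $\nu<\infty$, use (A) for $j=\nu-2$ and then (B) for $j=\nu-3,\dots,0$. If $\nu=\infty$, every $\cD_j$ has constant rank near $0$, so $\cD_{j+1}=\cD_j$ near $0$ for some $j$. For this $j$ use (A), then (B) for $p=2,3,\dots$, and finally Borel's theorem.
\end{proof}

Given a phase, choose a cut-off $\chi$ equal to $1$ near $0$, with $\operatorname{Im}\varphi\gtrsim|x|^2$ on its support, and put
$$
u_\lambda=\lambda^{\frac n4}\chi e^{i\lambda\varphi}\quad(\lambda\ge1),\qquad f_\sigma=\sum_{p\ge1}p^{-2}2^{-p\sigma}u_{2^p}\quad(\sigma\in\R).
$$

\begin{Lem}
\label{l3}
Assume $X\varphi=O(|x|^k)$ for an integer $k\geq0$, and put $l=\frac k2-1$.
\begin{enumerate}
\item[(a)] If $g\in H^t_\rho$, then $|(g,u_\lambda)|\lesssim\lambda^{-t}$ and $|(g,X_\mu u_\lambda)|\lesssim\lambda^{-t-l}$.
\item[(b)] $f_\sigma\in H^\sigma$, $Xf_\sigma\in H^{\sigma+l}$, and $WF(f_\sigma)$ is contained in the ray through $\rho$.
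\item[(c)] $|(f_\sigma,u_{2^p})|\gtrsim p^{-2}2^{-p\sigma}$ for large $p$. Hence $f_\sigma\notin H_\rho^{\sigma+\delta}$ for $\delta>0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $a$ be smooth, supported in $\operatorname{supp}\chi$, and $O(|x|^d)$ at $0$. In the variable $y=\lambda^{\frac12}x$, the functions $\lambda^{\frac d2}a\,e^{i\lambda(\varphi-\xi\cdot x)}$ are bounded in the Schwartz space. So the Fourier transform of $\lambda^{\frac n4}ae^{i\lambda\varphi}$ at $\eta$ is, for every $N$,
\begin{equation}
\label{ft}
O\big(\lambda^{-\frac n4-\frac d2}(1+\lambda^{-\frac12}|\eta-\lambda\xi|)^{-N}\big).
\end{equation}
Since $Xu_\lambda=\lambda^{\frac n4}(i\lambda\chi X\varphi+X\chi)e^{i\lambda\varphi}$, we get $\no{u_\lambda}_t\lesssim\lambda^t$ and $\no{Xu_\lambda}_t\lesssim\lambda^{t-l}$ for all real $t$.

The functions $u_\lambda$ decay exponentially away from $x=0$. Together with \eqref{ft}, this shows that $\no{Au_\lambda}_t=O(\lambda^{-\infty})$ whenever $A$ is of order $-\infty$ near $\rho$. Statements (a) and (b) follow.

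Finally $\no{u_\lambda}$ has a positive limit, and by \eqref{ft} we have $(u_\lambda,u_{\lambda'})=O(\lambda^{-\infty})$ uniformly for $1\le\lambda'\le\frac\lambda2$. This gives the inequality in (c). The last assertion follows by comparing it with (a).
\end{proof}

\section{Proof of Theorem~\ref{t1}, Theorem~\ref{t2} and Theorem~\ref{t3}}
\label{s4}
\noindent
{\it Terminology.}\hskip0.2cm
An element of $\Psi^m$ is \emph{negligible} if its symbols are uniformly of order $-\infty$ in $\Gamma$. Negligible operators form a two-sided ideal, and they map every family into every $\cH^t$. Membership in the classes of operators introduced below is understood modulo this ideal.

\begin{proof}[Proof of Theorem~\ref{t1}]
We show that, for any $\Gamma$ and any family $v$,
\begin{equation}
\label{famhalf}
Xv\in\cH^s\ \Longrightarrow\ Zv\in\cH^{s-\frac j2}\quad\text{for all $j$ and all $Z\in\cD_j$.}
\end{equation}
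It is enough to consider $Z\in\cB_j$. Let $v$ be bounded in $H^{-N}$. The conclusion is trivial for $s\le-N-1$. By induction in steps of $\frac12$ we may therefore assume that
\begin{equation}
\label{ind}
Zv\in\cH^{s-\frac{j+1}2}\qquad\text{for all $j$ and all $Z\in\cB_j$.}
\end{equation}
Take $A_0\in\Psi^s$ supported in $\Gamma$, put $A=J_\epsilon A_0$, and consider the finite numbers
$$
n_j=1+\max_{Z\in\cB_j}\no{AZv}_{-\frac j2}.
$$
We claim that
\begin{equation}
\label{convex}
n_j^2\lesssim n_{j-1}(n_{j-1}+n_j+n_{j+1}),\qquad j\ge1 .
\end{equation}

The fields of $\cB_{j-1}$ contribute at most $n_{j-1}$ to $n_j$. So let $V=[Y,Z]$ with $Y,Z\in\cB_{j-1}$, and put $w=AVv$ and $t=-\frac j2$. We have
$$
w=Y(AZv)-Z(AYv)+\big([A,Y]Zv-[A,Z]Yv\big),
$$
and the last term is bounded in $H^t$ by \eqref{ind}. We take the $H^t$ product with $w$, integrate by parts in the first two terms, and use \eqref{conj}:
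\begin{equation}
\label{w}
\begin{split}
\no w_t^2&\lesssim n_{j-1}\big(\no{\bar Yw}_{t-\frac12}+\no{\bar Zw}_{t-\frac12}+\no w_t\big)\\
&\lesssim n_{j-1}\big(\no{Yw}_{t-\frac12}+\no{Zw}_{t-\frac12}+n_j\big).
\end{split}
\end{equation}
Next,
$$
Yw=A[Y,V]v+V(AYv)+[A,V]Yv+[Y,A]Vv .
$$
We measure the four terms in $H^{t-\frac12}$. The first is at most $n_{j+1}$, because $[Y,V]\in\cB_{j+1}$. The second is $\lesssim\no{AYv}_{t+\frac12}\le n_{j-1}$. The last two are bounded by \eqref{ind}. The same holds for $Zw$, so \eqref{w} gives \eqref{convex}.

Now take any $K\geq1$ with $s-\frac K2\le-N-1$. Then $n_K\lesssim1$, and $n_0\lesssim1$ by hypothesis. Put $M=\max_{j\le K}n_j$. By \eqref{convex}, $n_j^2\lesssim n_{j-1}M$ for $1\le j<K$, and hence $n_j\lesssim M^{1-2^{-j}}$. Therefore $M\lesssim M^{1-2^{-K}}$, that is, $M\lesssim1$. Letting $\epsilon\to0$ we obtain \eqref{famhalf}, and with it \eqref{half}.

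Suppose that $\nu=\nu(\rho)<\infty$. Since \eqref{depth} fails for $k=\nu+1$, either some $Z\in\cD_\nu$ is elliptic at $\rho$, or some $Z\in\cD_{\nu-1}$ has $\cL_\rho(Z,Z)<0$. The same is then true throughout any small conic neighborhood $\Gamma$ of $\rho$. We combine \eqref{famhalf} with ellipticity in the first case, and with Lemma~\ref{l1}(b) in the second. In both cases
\begin{equation}
\label{loss}
Xv\in\cH^s\ \Longrightarrow\ v\in\cH^{s-l},\qquad l:=\tfrac\nu2-1 .
\end{equation}
Finally, the commutators of length $\le h$ belong to $\cD_{h-1}$, so \eqref{bracket} implies $\nu\le h-1$.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{t2}.}\hskip0.2cm
We may suppose that $\rho$ lies over $0$. If $\nu=\infty$, Lemmas~\ref{l2} and \ref{l3} show that $Xf_0$ is smooth and $\rho\in WF(f_0)$. This is (ii).

From now on $\nu<\infty$ and $l=\frac\nu2-1$. Let $\Gamma$ be a conic neighborhood of $\rho$ so small that \eqref{loss} holds and that, for each $j\le\nu-2$, the fields of Definition~\ref{d1} generate $\cD_j$ and have invertible Levi matrix on a neighborhood of $\overline\Gamma$. We are free to shrink $\Gamma$.

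\smallskip
\noindent
{\it Step 1. Operators controlled by the system.}
Let $\cE_j=\cD_j+\overline{\cD_j}+C^\infty$, a space of differential operators of order $\le1$. For $j\ge0$ and $m\in\R$ we define $F^m_j\subset\Psi^m$ by descending recursion:
\begin{equation}
\label{F}
\begin{aligned}
F_j^m&=\Psi^m&&\text{if }j\ge\nu-1,\\
F_j^m&=\Psi^{m-1}\cD_{j+1}+\cE_jF_{j+1}^{m-1}&&\text{if }j\le\nu-2 .
\end{aligned}
\end{equation}
A product of spaces means the set of finite sums of products. Note that the inclusion $\Psi^{m-1}\cD_{j+1}+\cE_jF_{j+1}^{m-1}\subset F^m_j$ holds for every $j$.

\begin{Lem}
\label{l4}
Let $R\in F_j^m$.
\begin{enumerate}
\item[(a)] If $B\in\Psi^{m'}$, then $BR\in F_j^{m+m'}$.
\item[(b)] If $Z\in\cD_j$, then $[Z,R]\in F^m_{j+1}$.
\item[(c)] If $Xv\in\cH^t$, then $Rv\in\cH^{t-m+\frac{1-j}2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $j\ge\nu-1$, (a) and (b) are clear, and (c) follows from \eqref{loss} because $\frac{1-j}2\le-l$. Let $j\le\nu-2$ and assume the lemma for all larger indices.

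Suppose first that $R=CY$ with $C\in\Psi^{m-1}$ and $Y\in\cD_{j+1}$. Then (a) is obvious and (c) follows from \eqref{famhalf}. For (b) we have $[Z,R]=[Z,C]Y+C[Z,Y]\in\Psi^{m-1}\cD_{j+2}$.

Suppose next that $R=VR'$ with $V\in\cE_j$ and $R'\in F^{m-1}_{j+1}$. We have $BR=V(BR')+[B,V]R'$. Both $BR'$ and $[B,V]R'$ lie in $F_{j+1}^{m+m'-1}$, and $1\in\cE_j$. This gives (a). For (b),
$$
[Z,R]=[Z,V]R'+V[Z,R']\in\Psi^1F^{m-1}_{j+1}+\cE_{j+1}F^{m-1}_{j+2}\subset F^m_{j+1}.
$$
For (c), put $\sigma=t-m+\frac{1-j}2$. By the inductive hypothesis $R'v\in\cH^{\sigma+\frac12}$. For $Z\in\cD_j$ we write
$$
ZR'v=R'Zv+[Z,R']v .
$$
The first term is in $\cH^{\sigma+\frac12}$ by \eqref{famhalf}. The second is in $\cH^\sigma$, because $[Z,R']\in F^{m-1}_{j+2}$. Thus $ZR'v\in\cH^\sigma$, and Lemma~\ref{l1}(a) gives $\bar ZR'v\in\cH^\sigma$. Hence $VR'v\in\cH^\sigma$.
\end{proof}

\noindent
{\it Step 2. Correction of the microlocalizers.}
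By Lemma~\ref{l4}(c), an operator of $F^m_0$ is controlled by the system with half a derivative to spare. We now arrange that the commutators with $X$ belong to this class.

\begin{Pro}
\label{p1}
There are finitely many fixed classical, properly supported operators $C_\gamma,C'_\gamma$ with the following property. If $A\in\Psi^s$ is self-adjoint, then $\tilde A=\sum_\gamma C_\gamma AC'_\gamma$ is a self-adjoint element of $\Psi^s$, and
$$
[X_\mu,\tilde A]\in F_0^s,\qquad\mu=1,\dots,r .
$$
If $A$ is a single classical operator, then $A$ and $\tilde A$ have the same principal symbol at $\rho$.
\end{Pro}

\begin{proof}
Say that $A$ is \emph{$j$-adapted} if $[Z,A]\in F^s_j$ for all $Z\in\cD_j$. Every $A\in\Psi^s$ is $j$-adapted for $j\ge\nu-1$; in particular there is nothing to do if $\nu\le1$. Let $0\le j\le\nu-2$, and let $A$ be self-adjoint and $(j+1)$-adapted. We construct a self-adjoint $j$-adapted operator $A'$.

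Let $Z_1,\dots,Z_q$ be the generators of $\cD_j$. The principal symbol of $[Z_b,Z_c^*]$ is $\cL(Z_b,Z_c)$. Choose classical operators $G_{ca}$ of order $-1$ whose principal symbols form the inverse of this matrix on $\Gamma$, and put
$$
W_a=\sum_cZ_c^*G_{ca},\qquad \cV=\cE_j\Psi^{-1}.
$$
Since $[Z_b,W_a]=\sum_c\big([Z_b,Z_c^*]G_{ca}+Z_c^*[Z_b,G_{ca}]\big)$, we have
\begin{equation}
\label{dual}
W_a\in\cV,\qquad [Z_b,W_a]-\delta_{ab}\in\cV .
\end{equation}
By \eqref{F} and Lemma~\ref{l4}(a), $\cV F^s_{j'+1}\subset F^s_{j'}$ for all $j'\ge j$. Hence
\begin{equation}
\label{VF}
\cV^pF^s_{j+p}\subset F^s_j,\qquad p\ge0 .
\end{equation}

For a word $\alpha=(a_1,\dots,a_p)$ in the letters $1,\dots,q$ put
$$
W_\alpha=W_{a_1}\cdots W_{a_p},\qquad A_\alpha=[Z_{a_1},[Z_{a_2},\dots,[Z_{a_p},A]\dots]] .
$$
Any $p\ge1$ successive commutators with fields of $\cD_{j+1}$ send $A$ into $F^s_{j+p}$. Indeed, this is the hypothesis for $p=1$, and Lemma~\ref{l4}(b) gives the inductive step. In particular $A_\alpha\in F^s_{j+p}$. By Jacobi's identity, exchanging two adjacent letters of $\alpha$ changes $A_\alpha$ by an expression with only $p-1$ commutators, one of them with a field $[Z_a,Z_b]\in\cD_{j+1}$. Therefore
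\begin{equation}
\label{perm}
A_\alpha-A_{\alpha'}\in F^s_{j+p-1}\qquad\text{if $\alpha'$ is a permutation of $\alpha$.}
\end{equation}

Fix a letter $b$ and define
$$
S_p=\sum_{|\alpha|=p}W_\alpha A_\alpha,\qquad T_p=\sum_{|\alpha|=p}W_\alpha[Z_b,A_\alpha],
$$
so that $S_0=A$ and $T_0=[Z_b,A]$. For $p\ge1$, Leibniz' rule gives
$$
[Z_b,S_p]=T_p+\sum_{|\alpha|=p}\sum_{d=1}^pW_{a_1}\cdots[Z_b,W_{a_d}]\cdots W_{a_p}A_\alpha .
$$
We replace $[Z_b,W_{a_d}]$ by $\delta_{a_db}$. By \eqref{dual}, the error lies in $\cV^pF^s_{j+p}$. We then move the letter $a_d=b$ to the first place in $A_\alpha$. By \eqref{perm}, the error lies in $\cV^{p-1}F^s_{j+p-1}$. In view of \eqref{VF},
$$
[Z_b,S_p]\equiv T_p+p\,T_{p-1}\pmod{F^s_j}.
$$
Put $B=\sum_{p=1}^\nu\frac{(-1)^p}{p!}S_p$. The resulting sum telescopes:
$$
[Z_b,A+B]\equiv\tfrac{(-1)^\nu}{\nu!}T_\nu\pmod{F_j^s}.
$$
Moreover $T_\nu\in\cV^\nu\Psi^s=\cV^\nu F^s_{j+\nu}\subset F^s_j$. Thus $[Z_b,A+B]\in F^s_j$.

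It remains to restore self-adjointness. Every term of $B$ begins with some $W_a$, so $B=\sum_cZ_c^*B_c$ with $B_c\in\Psi^{s-1}$. Hence
$$
[Z_b,B^*]=\sum_c\big([Z_b,B_c^*]Z_c+B_c^*[Z_b,Z_c]\big)\in\Psi^{s-1}\cD_{j+1}\subset F^s_j .
$$
So $A'=A+B+B^*$ is self-adjoint and $[Z_b,A']\in F^s_j$ for all $b$. For a smooth function $f$ we also have $[fZ_b,A']=f[Z_b,A']+[f,A']Z_b\in F^s_j$. Thus $A'$ is $j$-adapted.

Because $A^*=A$, the operator $A'$ is a finite sum of terms $CAC'$ with fixed classical $C,C'$. The symbols of the $Z_c$ vanish at $\rho$, so for classical $A$ the principal symbol at $\rho$ is unchanged. Performing the construction for $j=\nu-2,\dots,0$ we obtain $\tilde A$.
\end{proof}

\noindent
{\it Step 3. Regularity.}
The second alternative in the next statement will be needed for optimality.

\begin{Pro}
\label{p2}
Let $Xu\in H_\rho^{s-\frac12}$ and $Pu\in H_\rho^{s+a}$. Assume that either $a=l$ or $u\in H^{s-a}_\rho$. Then $Xu\in H^s_\rho$.
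\end{Pro}

\begin{proof}
Shrink $\Gamma$ so that the hypotheses hold throughout $\Gamma$. Let $A_0$ be a classical self-adjoint operator of order $s$, supported in $\Gamma$ and elliptic at $\rho$. Apply Proposition~\ref{p1} to the family $A=J_\epsilon A_0J_\epsilon$. The family $\tilde A$ is supported in $\Gamma$, and each of its members is smoothing. Put
$$
R=[X,\tilde A],\qquad w=\tilde Au\in C^\infty_c,\qquad\kappa=1+\no{Xw}.
$$
We have $Xw=\tilde AXu+Ru$ and $\tilde AXw=X\tilde Aw-Rw$. Since $\tilde A$ is self-adjoint, it follows that
\begin{equation}
\label{energy}
\no{Xw}^2=(\tilde APu,w)-(Xu,Rw)+(Ru,Xw).
\end{equation}

The components of $R$ lie in $F_0^s$ and are supported in $\Gamma$. Since $Xu\in\cH^{s-\frac12}$, Lemma~\ref{l4}(c) gives $\no{Ru}\lesssim1$. So the third term of \eqref{energy} is $O(\kappa)$.

The family $w/\kappa$ satisfies $X(w/\kappa)\in\cH^0$. By Lemma~\ref{l4}(c), $Rw/\kappa\in\cH^{\frac12-s}$. So the second term is $O(\kappa)$.

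For the first term, $\tilde APu$ is bounded in $H^a$. Also $\no w_{-a}\lesssim\kappa$: this follows from \eqref{loss} applied to $w/\kappa$ if $a=l$, and from $u\in\cH^{s-a}$ otherwise. So the first term is $O(\kappa)$ too.

Thus $\kappa^2\lesssim\kappa$, and $\tilde AXu=Xw-Ru$ is bounded in $L^2$. As $\epsilon\to0$ it converges in the sense of distributions to $\tilde A_0Xu$. Hence $\tilde A_0Xu\in L^2$. Since $\tilde A_0$ is elliptic of order $s$ at $\rho$, we conclude that $Xu\in H^s_\rho$.
\end{proof}

Let $Pu\in H^{s+l}_\rho$. We have $Xu\in H^{s-N}_\rho$ for some integer $N$, and $2N$ applications of Proposition~\ref{p2} with $a=l$ give $Xu\in H^s_\rho$. By Theorem~\ref{t1}, $u\in H^{s-l}_\rho$. So $P$ loses at most $2l=\nu-2$ derivatives at $\rho$. All points near $\rho$ are nondegenerate of depth $\le\nu$, so the upper bounds for $X$ and $P$ hold on a fixed conic neighborhood of $\rho$. This gives microhypoellipticity.

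\smallskip
\noindent
{\it Step 4. Optimality.}
Take the phase of Lemma~\ref{l2} and use Lemma~\ref{l3} with $k=\nu$. Then $Xf_\sigma\in H^{\sigma+l}$ and $f_\sigma\notin H_\rho^{\sigma+\delta}$ for all $\delta>0$. So $X$ loses exactly $l$ derivatives.

For $P$ we solve an equation with datum $f=f_l$. Fix $N>l+1$ and a bounded open set $U\supset\operatorname{supp}\chi$. The functions $\psi\in C^\infty_c(U)$ with $\no{X\psi}^2+\no\psi^2_{-N}\le1$ form a family, which belongs to $\cH^{-l}$ by \eqref{loss}. Since $f\in H^l$ and $WF(f)$ lies in the ray through $\rho$, we get
$$
|(f,\psi)|^2\lesssim\no{X\psi}^2+\no\psi^2_{-N},\qquad\psi\in C^\infty_c(U).
$$
We apply Riesz' theorem in the closure of $C^\infty_c(U)$ in the Hilbert space $\{v\in H^{-N}:Xv\in L^2\}$. It provides $v\in H^{-N}$ with $Xv\in L^2$ and
\begin{equation}
\label{riesz}
(Xv,X\psi)+(v,\psi)_{-N}=(f,\psi),\qquad\psi\in C^\infty_c(U).
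\end{equation}
Thus $Pv=f-\Lambda^{-2N}v$ in $U$, and so $Pv\in H^l_{\rm loc}(U)$.

Suppose that $v\in H_\rho^{-l+2\delta}$ for some $0<\delta\le\frac12$. Proposition~\ref{p2}, with $s=\delta$ and $a=l-\delta$, gives $Xv\in H^\delta_\rho$. Taking $\psi=u_\lambda$ in \eqref{riesz} and using Lemma~\ref{l3}(a), we obtain
$$
|(f,u_\lambda)|\lesssim\lambda^{-l-\delta}+\lambda^{-N}.
$$
This contradicts Lemma~\ref{l3}(c). Hence $P$ loses exactly $2l$ derivatives, and Theorem~\ref{t2} is proved.\hfill$\Box$

\medskip
Corollary~\ref{c1} follows from the compactness of the unit cosphere at $x$, the upper semicontinuity of the depth, and the openness of the set of nondegenerate points of finite depth. For the exactness of the local loss, note that $Xf_\sigma$ and $Pv$ in Step 4 have the stated regularity in all of $U$.

\begin{Rem}
\label{rK}
The proof also recovers Kohn's theorem. Let $X=(\bar L,\bar z^kL)$, $k\ge1$, and $\rho=(0,dt)$. The module $\cD_j$ is generated by $\bar L$ and $Y_0,\dots,Y_j$, where
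$$
Y_j=(\operatorname{ad}\bar L)^j(\bar z^kL)=c_jL\bar z^{k-j}+c_j'\di_t\bar z^{k-j+1},\qquad 0\le j\le k+1,
$$
with $c_{k+1}=0$ and $c'_j\ne0$ for $j\ge1$. It follows that $\nu(\rho)=k+1$. Up to translations in $t$, this is the only direction of depth $>1$.

Nondegeneracy was used only in Lemma~\ref{l2} and in Step 2. In place of Lemma~\ref{l2}, take $\varphi=w+iw^2$ with $w=t+i|z|^2$. In Step 2, use the single field $Z_1=\bar L$ at every level. It then remains to check that $[Y_d,\Psi^s]\subset F^s_j$ for $d\le j\le k-1$.

We have $F_k^0=\Psi^0$. The formula for $Y_{j+1}$, the inclusion $L\in\cE_j$ and the ellipticity of $\di_t$ on $\Gamma$ show, by descending induction, that $\bar z^{k-j}\in F^0_j$ for $0\le j\le k$. Hence
$$
[\bar z^p,\Psi^s]\subset\sum_{e=1}^p\Psi^{s-e}\bar z^{p-e}\subset\sum_{e=1}^pF^{s-e}_{j+e-1}\subset F_j^{s-1}\qquad\text{if }p>k-j .
$$
Leibniz' rule now gives $[Y_d,\Psi^s]\subset F^s_j+LF^{s-1}_{j+1}+\di_tF_j^{s-1}\subset F^s_j$. So $P$ is hypoelliptic and loses exactly $k-1$ derivatives, and $X$ loses exactly $\frac{k-1}2$.
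\end{Rem}

\begin{proof}[Proof of Theorem~\ref{t3}]
The coefficients of the fields of $\cB_j$ are polynomials in the derivatives of order $\le j$ of the coefficients of $X$. So, for $j\le n$, their values and their Levi matrices over $0$ are polynomial functions on the real vector space $J$.

Let $J_1\subset J$ be the set where the dimensions of $\cD_j(0)$ and of $\cD_j(0)+\overline{\cD_j(0)}$ take their maximal values for all $j\le n$. It is the complement of a proper real algebraic set. For the pair $\di_1$, $\sum_{a=2}^nx_1^{a-2}\di_a$ we have $\cD_n(0)=\C^n$. Hence on $J_1$ the bracket condition holds, and $\nu(0)\le n$ is determined by the jet. Also, each $\cD_j$ has constant rank near $0$, because its rank at $0$ is the largest possible.

The function $\nu(0)$ on $J_1$ is upper semicontinuous and takes finitely many values. So it is locally constant on an open dense set $J_2\subset J_1$. Let $J_3$ be the set of jets of $J_2$ for which, with $k=\nu(0)$, there is a real $\xi\ne0$ such that
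\begin{equation}
\label{witness}
\xi\text{ annihilates }\cD_{k-1}(0),\qquad\cL_{(0,\xi)}\text{ is positive definite on }\cD_{k-2}(0).
\end{equation}
Such a point $(0,\xi)$ is nondegenerate of depth $k$. Theorem~\ref{t1} bounds the loss of $X$ at every point over $0$, and Theorem~\ref{t2} applies at $(0,\xi)$. So (i) and (ii) hold on $J_3$. The real annihilator of $\cD_{k-1}(0)$ has constant dimension on $J_1$ and therefore varies continuously. Hence $J_3$ is open.

To see that $J_3$ is dense, take a jet in $J_2$ and a covector $\xi$ of maximal depth $k$. Represent the jet by polynomial fields and regard them as holomorphic fields in $\C^n$. Choose $e\in\R^n$ with $\xi\cdot e=1$, pull the fields back by the local biholomorphism
$$
\Phi_\epsilon(x)=x+i\epsilon(x\cdot x)e,\qquad\epsilon>0,
$$
and restrict them to $\R^n$. This operation commutes with brackets. It changes the coefficient vector $z(x)$ of a field $Z$ into
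$$
z(x)-2i\epsilon(x\cdot z(0))e+O(|x|^2).
$$
So the spaces $\cD_j(0)$ are unchanged, while by \eqref{theta} the number $\cL_{(0,\xi)}(Z,Z)$ increases by $4\epsilon|z(0)|^2$. The new jet tends to the old one as $\epsilon\to0$. For small $\epsilon$ it lies in $J_2$, still has $\nu(0)=k$, and satisfies \eqref{witness}. Thus $J_3$ is dense.

We finally arrange (iii). Let $k\geq2$, $n\ge(2r)^{2^k}$ and $M=2^{k-1}$. In the free complex Lie algebra on $y_1,\dots,y_r,\bar y_1,\dots,\bar y_r$, let $\mathfrak f$ be the span of the commutators of length $\le M$. Then $\dim\mathfrak f\le(2r)^{2M}\le n$. Substituting $X_\mu,\bar X_\mu$ for $y_\mu,\bar y_\mu$ and evaluating at $0$, we get a linear map $\mathfrak f\to\C^n$. It commutes with conjugation and depends polynomially on the jet. It is injective when the real and imaginary parts of the $X_\mu$ are the generators of the free nilpotent group of step $M$, with extra variables added to reach dimension $n$. So it is injective on an open dense subset of $J$. For a jet in this subset, every real linear form on $\mathfrak f$ is induced by a real covector.

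Let $\{z_a\}$ be a basis of the span of $\cB_{k-2}$, formed with the letters $y_\mu$. In the free associative algebra, $[z_a,\bar z_b]=z_a\bar z_b-\bar z_bz_a$. Its component on the words which begin with an unbarred letter is $z_a\bar z_b$. Hence the elements $[z_a,\bar z_b]\in\mathfrak f$ are linearly independent modulo the commutators of the $y_\mu$ alone and those of the $\bar y_\mu$ alone.

So there is a linear form on $\mathfrak f$ which vanishes on the latter commutators and takes the value $i\delta_{ab}$ on $[z_a,\bar z_b]$. These conditions are invariant under conjugation, so the form can be taken real. The corresponding covector satisfies \eqref{depth}, and thus $\nu(0)\ge k$. We let $\mathcal O$ be the intersection of $J_3$ with the finitely many open dense sets obtained in this way.
\end{proof}

\end{document}
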